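\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\gL}{\mathfrak{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\M}{\mathrm{M}}
\newcommand{\one}{\mathbf{1}}

\title{Damping of Bogoliubov excitations in the mean-field regime}
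\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ bosons in a well of finite depth in $\R^3$, with a pair interaction of order $1/N$, on the kinetic time scale $t\sim N$. We prove that the bound excitations of the condensate, which are stable in Bogoliubov's theory, obey on this scale a Lindblad equation with rates given by Fermi's golden rule. They decay by ejecting atoms from the well. This includes Beliaev's process, in which one quasi-particle splits into two. The spectral assumptions are verified for weak, $N$-independent interactions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is about the lifetime of the elementary excitations of a Bose--Einstein condensate. We take $N$ bosons in the \emph{mean-field regime}, held by a well of finite depth, and follow them for times proportional to $N$.

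The particles may have $q\ge1$ internal states, so the one-body space is $\gH=L^2(\R^3;\mathbb C^q)$. The wave function $\Psi_N(t)=e^{-itH_N}\Psi_N(0)$ lies in $\gH^N=\bigotimes^N_{\rm sym}\gH$, and
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N\big(-\Delta_{x_j}+V(x_j)\big)+\frac1N\sum_{1\le j<k\le N}w(x_j-x_k).
\end{equation}
Throughout, $V$ is a real symmetric $q\times q$ matrix, equal to a constant matrix plus a Schwartz function. The interaction $w$ is a real, even, scalar Schwartz function with $\widehat w\ge0$.

A condensate at rest is a normalized solution of the Hartree equation
\begin{equation}\label{eq:Hartree}
hu=0,\qquad h=-\Delta+V+w*|u|^2-\mu .
\end{equation}
Let $\gH_+=\{u\}^\perp$, and let $\cF_+$ be the bosonic Fock space over $\gH_+$. The \emph{excitation map} of \cite{LNSS} is the isometry
\[
U_N:\gH^N\to\cF_+,\qquad \sum_{n=0}^Nu^{\otimes(N-n)}\otimes_s\phi_n\mapsto\bigoplus_{n=0}^N\phi_n .
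\]
Lewin, Nam and Schlein \cite{LNS} used it to study the dynamics directly in $\gH^N$. They showed that, for fixed $t$, the vector $U_N\Psi_N(t)$ converges in norm to the evolution generated by Bogoliubov's quadratic Hamiltonian.

That Hamiltonian describes free quasi-particles. In a well of finite depth there are bound ones, the collective modes of the condensate, and unbound ones, which are atoms that escape. The occupation numbers of the bound modes are conserved. However, the first term neglected by Bogoliubov's theory is cubic and of size $N^{-1/2}$. Fermi's golden rule then predicts that the modes decay at a rate of order $1/N$. For the homogeneous gas this prediction is due to Beliaev \cite{Bel}. To derive such a damping from the Schr\"odinger equation one has to reach times $t\sim N$, whereas estimates that grow exponentially in time stop at $t\sim\log N$.

Our purpose is to carry out this derivation for \eqref{eq:HN}. Let $\rho_{N,m}(t)$ be the density matrix of the bound modes on the event that $m$ quasi-particles are unbound, and let $\bH_b$ be the Bogoliubov energy of the bound modes. We show that
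\begin{equation}\label{eq:intro}
\boxed{\lim_{N\to\infty}\ \sup_{0\le t\le\tau_0N}\ \sum_{m\ge0}\Tr\Big|\rho_{N,m}(t)-e^{-it\bH_b}\varrho_m(t/N)e^{it\bH_b}\Big|=0}
\end{equation}
for every $\tau_0>0$, where $\varrho$ solves an $N$-independent Lindblad equation. In particular we obtain an exponential decay law, and the exact time scale on which Bogoliubov's theory breaks down.

For fixed times, the norm approximation of \cite{LNS} has been extended to all orders in $N^{-1/2}$ \cite{BPPS} and to the Gross--Pitaevskii regime \cite{COS}. Long times have been reached for condensates that disperse \cite{DL,NNS}. For a homogeneous confined gas, Benedikter, Boccato and Morellini \cite{BBM} recently obtained a quasi-free approximation whose error grows only linearly in time. These works concern regimes in which collisions of quasi-particles are negligible. Chen and Hott \cite{CH} identified Boltzmann collision terms in the fluctuation dynamics, on time scales where they are a small correction. Derezi\'nski, Li and Napi\'orkowski \cite{DLN} computed Beliaev's rate, starting from an effective Hamiltonian. As far as we know, \eqref{eq:intro} is the first derivation from an $N$-boson Hamiltonian of quasi-particle damping as an effect of order one. We do not treat the homogeneous gas, nor positive temperature.

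We keep the framework of \cite{LNS}, but we replace its Gronwall estimates by two bounds that hold uniformly in time. The first, on the number of excitations, comes from the conservation of energy. The second says that almost no atoms travel \emph{towards} the condensate. We prove it by a pull-through argument, in which the removal of one atom intertwines the excitation Hamiltonians of $N$ and $N-1$ particles. Second-order averaging, in the spirit of \cite{Kurtz,Davies}, then gives the limit.

Section~\ref{sec:main} contains the precise statements, and Section~\ref{sec:comparison} compares them with related theories. The excitation Hamiltonian is analyzed in Section~\ref{sec:excitation}, and \eqref{eq:intro} is proved in Section~\ref{sec:convergence}. The one-body analysis is in two appendices.

\section{Main result}\label{sec:main}

\noindent{\bf Notation.} Inner products are linear in the second entry. We write $\eps=N^{-1/2}$, $\langle s\rangle=1+|s|$, $X=L^1\cap L^2$, $X^*=L^2+L^\infty$, and $\cS$ for the Schwartz class. On Fock space, $a^*,a,\dG,\cN,\Omega$ have their usual meaning, $a^\#$ is $a$ or $a^*$, and $\varphi(f)=a^*(f)+a(f)$. Braces denote anticommutators. Constants $C$ do not depend on $N$ or $t$.

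\medskip
Our first assumption is that the condensate is stable.
\begin{itemize}
\item[(A1)] Equation \eqref{eq:Hartree} has a real normalized solution $u\in\cS$, and $h\ge c_0>0$ on $\gH_+$.
\end{itemize}
Let $\nu$ be the finite positive measure that gives the weight $(2\pi)^{-3}\widehat w(k)\,dk$ to each of the functions $\cos(k\cdot x)$ and $\sin(k\cdot x)$. Then
\begin{equation}\label{eq:nu}
w(x-y)=\int g(x)g(y)\,d\nu(g).
\end{equation}
Put $Q=1-|u\rangle\langle u|$, $v_g=Qgu$ and $g_u=\langle u,gu\rangle$. The Bogoliubov Hamiltonian and its cubic correction are the following operators on $\cF_+$:
\[
\bH=\dG(h)+\frac12\int\varphi(v_g)^2\,d\nu,\qquad
\bH_3=\frac12\int\big\{\varphi(v_g),\dG(Q(g-g_u)Q)\big\}\,d\nu .
\]
In Appendix~\ref{app:diag} we construct a Bogoliubov transformation $\bU$ and a real operator $\xi\ge c_0$ on $\gH_+$ such that
\begin{equation}\label{eq:diag}
\bU^*\bH\,\bU=\bH_0+E_0,\qquad \bH_0=\dG(\xi),\qquad E_0\ge0 .
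\end{equation}
The operator $\xi$ differs from $h$ by a Schwartz kernel. We assume the following about it.
\begin{itemize}
\item[(A2)] There are finitely many real orthonormal eigenfunctions $\psi_j\in\cS\cap\gH_+$ of $\xi$, with eigenvalues $e_j$, such that $P_c=Q-\sum_j|\psi_j\rangle\langle\psi_j|$ satisfies
\[
\|e^{is\xi}P_cf\|_{X^*}\le C\langle s\rangle^{-3/2}\|f\|_X\qquad\text{for all }s\in\R .
\]
\item[(A3)] $e_j\ne e_k+e_l$ for all $j,k,l$.
\end{itemize}
The $e_j$ may be degenerate, and they may be embedded in the continuous spectrum. Proposition~\ref{prop:weak} below verifies (A1)--(A3) for weak interactions.

We have $\cF_+=\cF_b\otimes\cF_c$, where $\cF_b$ is the Fock space of the modes $\psi_j$ and $\cF_c$ is the Fock space over $P_c\gH$. Put $b_j=a(\psi_j)$ and $c(f)=a(P_cf)$. Then $\bH_0=\bH_b+\bH_c$ with $\bH_b=\sum_je_jb_j^*b_j$. Let $\cN_c$ be the number operator of $\cF_c$ and $\chi_m=\one(\cN_c=m)$. For $\Xi\in\cF_+$ we define
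\[
\rho_m[\Xi]=\Tr_{\cF_c}\big(\chi_m|\Xi\rangle\langle\Xi|\big).
\]
The operator in \eqref{eq:intro} is $\rho_{N,m}(t)=\rho_m[\Xi_N(t)]$, where $\Xi_N(t)=\bU^*U_N\Psi_N(t)$.

There are three kinds of \emph{decay channels} $\ell$. Each has a monomial $L_\ell$, a released energy $\omega_\ell$ and a number $r_\ell$ of emitted atoms:
\[
\begin{array}{lll}
L_\ell=b_jb_k\ \ (j\le k), & \omega_\ell=e_j+e_k, & r_\ell=1;\\
L_\ell=b_k^*b_j, & \omega_\ell=e_j-e_k, & r_\ell=1;\\
L_\ell=b_j, & \omega_\ell=e_j, & r_\ell=2.
\end{array}
\]
In the first, two quanta merge into a free atom. The other two are Beliaev processes. By normal ordering, $\bU^*\bH_3\bU(\zeta\otimes\Omega)=\sum_LL\zeta\otimes F^L$ for $\zeta\in\cF_b$, where $L$ runs over the normal ordered monomials in the $b_j^\#$. Let $F_\ell$ be the $r_\ell$-particle component of $F^{L_\ell}\in\cF_c$. The golden rule rates are
\begin{equation}\label{eq:Gamma}
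\Gamma_{\ell'\ell}=\one(\omega_{\ell'}=\omega_\ell)\int_\R\big\langle F_{\ell'},e^{is(\bH_c-\omega_\ell)}F_\ell\big\rangle\,ds .
\end{equation}
The integral converges absolutely by (A2) and Lemma~\ref{lem:structure}. It equals $2\pi$ times a continuous spectral density. Hence $\Gamma$ is a positive semi-definite matrix, and $\Gamma_{\ell'\ell}=0$ unless $r_{\ell'}=r_\ell$ and $\omega_\ell>r_\ell c_0$.

The limiting equation, for a sequence $\varrho=(\varrho_m)_{m\ge0}$ of operators on $\cF_b$, is
\begin{equation}\label{eq:Lindblad}
\partial_\tau\varrho_m=(\gL\varrho)_m:=-i[\bK_m,\varrho_m]-\frac12\{\bG,\varrho_m\}+\sum_{\ell,\ell'}\Gamma_{\ell'\ell}\,L_\ell\,\varrho_{m-r_\ell}L_{\ell'}^* .
\end{equation}
Here $\bG=\sum\Gamma_{\ell'\ell}L_{\ell'}^*L_\ell$ and $\varrho_m=0$ for $m<0$. The self-adjoint operator $\bK_m$, defined in \eqref{eq:K}, is the second-order energy shift after $m$ atoms have left. Both $\bG$ and $\bK_m$ commute with $\bH_b$.

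Let $\mathcal R_\Lambda$ be the finite-dimensional space of sequences with $\varrho_m$ supported in $\{\bH_b+c_0m\le\Lambda\}$. It is invariant under $\gL$, which has Lindblad form there. So $e^{\tau\gL}$ is positive and trace preserving on each $\mathcal R_\Lambda$. It extends by density to a semigroup of contractions on the self-adjoint sequences with $\sum_m\Tr|\varrho_m|<\infty$.

\begin{theorem}[Kinetic limit of the excitations]\label{thm:main}
Assume {\rm(A1)--(A3)}. Let $\Psi_N(0)\in\gH^N$ be such that $\bU^*U_N\Psi_N(0)\to\Xi_0$ in $\cF_+$. Let $\varrho(\tau)$ be the solution of \eqref{eq:Lindblad} with $\varrho_m(0)=\rho_m[\Xi_0]$. Then \eqref{eq:intro} holds for every $\tau_0>0$.
\end{theorem}

The theorem applies, for instance, to $\Psi_N(0)=u^{\otimes N}$ and to states with finitely many quasi-particles. No energy bound is required of the initial data. The component $m=0$ decides how long Bogoliubov's approximation lasts.

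\begin{corollary}[Lifetime of the excitations]\label{cor:life}
In Theorem~\ref{thm:main}, let $\Xi_0=\zeta\otimes\Omega$ with $\|\zeta\|=1$.
\begin{itemize}
\item[(i)] If $0\le t_N=o(N)$, then
\[
\lim_{N\to\infty}\ \inf_{\theta\in\R}\big\|\Psi_N(t_N)-e^{i\theta}U_N^*\,e^{-it_N\bH}\,\bU\,\Xi_0\big\|=0 .
\]
\item[(ii)] If $\zeta$ is an eigenvector of $\bH_b$ with a simple eigenvalue, and $\gamma=\langle\zeta,\bG\zeta\rangle$, then for all $\tau\ge0$
\[
\lim_{N\to\infty}\big|\langle\Psi_N(0),\Psi_N(\tau N)\rangle\big|^2=e^{-\gamma\tau}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{eq:Lindblad}, $\varrho_0(\tau)=|\zeta_\tau\rangle\langle\zeta_\tau|$ with $\zeta_\tau=e^{-\tau(i\bK_0+\bG/2)}\zeta$. Testing \eqref{eq:intro} with $e^{-it\bH_b}\zeta$ gives
\[
\big|\langle e^{-it\bH_0}\Xi_0,\Xi_N(t)\rangle\big|^2=|\langle\zeta,\zeta_{t/N}\rangle|^2+o(1),
\]
uniformly for $t\le\tau_0N$. The right side tends to $1$ when $t=o(N)$, which proves (i). In case (ii), $\zeta$ is an eigenvector of $\bK_0$ and of $\bG$, so $|\langle\zeta,\zeta_\tau\rangle|^2=e^{-\gamma\tau}$.
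\end{proof}

When $\gamma>0$, the range of times in (i) is therefore optimal. The next result, proved in Appendix~\ref{app:weak}, shows that this happens.

\begin{proposition}[Weak interactions]\label{prop:weak}
Let $V={\rm diag}(z_1+V_1,\dots,z_q+V_q)$ with $z_p\in\R$ and real $V_p\in C_c^\infty(\R^3)$. Assume that zero is neither an eigenvalue nor a resonance of any $-\Delta+V_p$. Assume also that the bottom $E_*$ of the spectrum of $-\Delta+V$ is a simple isolated eigenvalue, and that the other eigenvalues $E_*+e_j^0$ satisfy $e_j^0\ne e_k^0+e_l^0$. Then {\rm(A1)--(A3)} hold for the interaction $\kappa w$, for all small $\kappa>0$.

Moreover, there are such $V$ and $w$ for which, for all small $\kappa>0$,
\begin{itemize}
\item[(a)] $q=1$, there is one bound mode, and the channel $b_1^2$ has $\Gamma_{\ell\ell}>0$;
\item[(b)] $q=2$, there are two bound modes, and the channel $b_1^*b_2$ has $\Gamma_{\ell\ell}>0$.
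\end{itemize}
\end{proposition}

In case (a), the probability $p_n$ of finding $n$ quanta in the mode solves
\[
\partial_\tau p_n=\Gamma_{\ell\ell}\big((n+2)(n+1)p_{n+2}-n(n-1)p_n\big).
\]
In case (b), the single quasi-particle $\zeta=b_2^*\Omega$ decays exponentially, with a lifetime proportional to $N$.

\section{Comparison with Hartree theory and the weak coupling limit}\label{sec:comparison}

Suppose that the $e_j$ are rationally independent. Then the diagonal of $\varrho$ in the occupation basis solves a classical master equation. Up to the constants $\Gamma_{\ell\ell}$, its jump rates are $n_jn_k$ (or $n_j(n_j-1)$ if $j=k$), $n_j(n_k+1)$ and $n_j$ for the three kinds of channels. These are the factors of the bosonic Boltzmann equation when the continuum is empty.

Their quadratic parts have a counterpart for nonlinear wave and Schr\"odinger equations. There, internal modes lose energy to radiation by a nonlinear golden rule, as shown by Soffer and Weinstein \cite{SW1,SW2} and by Tsai and Yau \cite{TY}. Resonance cascades for mean-field equations with a photon field are studied in \cite{CM}. Our use of local decay is modeled on \cite{SW1}. With finitely many quanta, however, the linear parts of the rates are equally important. They are the reason why the last quantum survives in case (a), and why a single quantum decays in case (b).

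Equation \eqref{eq:Lindblad} has the form found by Davies \cite{Davies} for a small system weakly coupled to a free reservoir. His theorem does not apply here. The coupling is unbounded, the reservoir consists of the same interacting atoms, and every escaped atom keeps acting on the modes through the depletion of the condensate. The last effect is why $\bK_m$ depends on $m$.

\section{The excitation Hamiltonian}\label{sec:excitation}

\subsection{Expansion in powers of $N^{-1/2}$}

Completing a square, as in \cite{Sei}, we get from \eqref{eq:nu}
\[
H_N=\sum_{j=1}^Nh_j+\frac1{2N}\int\Big(\sum_{j=1}^Ng(x_j)-Ng_u\Big)^2d\nu+\text{const}.
\]
On $\{\cN\le N\}$, the map $U_N$ turns $a^*(u)a(u)$ into $N-\cN$ and $a^*(f)a(u)$ into $a^*(f)\sqrt{N-\cN}$, and it leaves $a^*(f)a(f')$ unchanged, for $f,f'\in\gH_+$; see \cite[Section 4.1]{LNS}. For a fixed integer $m\ge0$ we define on all of $\cF_+$
\begin{gather*}
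\sigma_m[g]=\Big(a^*(v_g)\sqrt{(1-\eps^2(\cN+m))_+}+{\rm h.c.}\Big)+\eps\,\dG(QgQ)-\eps g_u(\cN+m),\\
\cL_m=\dG(h)+\frac12\int\sigma_m[g]^2\,d\nu\ \ge\ c_0\cN .
\end{gather*}
On $\{\cN\le N-m\}$, which it leaves invariant, $\cL_m$ is a bounded perturbation of $\dG(h)$. On the complement it conserves $\cN$. Hence it is self-adjoint. The rules above give $U_NH_NU_N^*=\cL_0+{\rm const}$ on $\{\cN\le N\}$. Dropping a phase, we may therefore write
\[
\Xi_N(t)=\bU^*e^{-it\cL_0}\bU\,\Xi_N(0).
\]
The operator $\cL_m$ plays the same role for $N-m$ atoms with the same coupling $1/N$.

For operators, $R=O(\delta)$ will mean that, for some $k_0$ and all $k\ge0$,
\[
\|(\cN+1)^kR\Phi\|\le C_k\,\delta\,\|(\cN+1)^{k+k_0}\Phi\| .
\]
Conjugation by $\bU$ preserves this property. Expanding the square root gives $\sigma_m=\varphi(v_g)+\eps\sigma_m'+\eps^2\sigma_m''+O(\eps^4)$, uniformly on the support of $\nu$, where
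\[
\sigma_m'=\dG(QgQ)-g_u(\cN+m),\qquad \sigma_m''=-\tfrac12a^*(v_g)(\cN+m)+{\rm h.c.}
\]
Consequently
\begin{equation}\label{eq:expansion}
\bU^*\cL_m\bU=E_0+\bH_0+\eps\bW_{1,m}+\eps^2\bW_{2,m}+O(\eps^3),
\end{equation}
with the $N$-independent operators
\begin{align*}
\bW_{1,m}&=\frac12\int\bU^*\{\varphi(v_g),\sigma_m'\}\,\bU\,d\nu,\\
\bW_{2,m}&=\frac12\int\bU^*\big((\sigma_m')^2+\{\varphi(v_g),\sigma_m''\}\big)\bU\,d\nu .
\end{align*}
We write $\bW_i=\bW_{i,0}$. Note that $\bW_1=\bU^*\bH_3\bU$.

\subsection{Structure of the cubic and quartic terms}

For a bounded scalar function $W$ let
\[
\bD[W]=\dG(P_cWP_c)=\int W(y)\,c_y^*c_y\,dy ,
\]
where $c_y$ is the operator-valued distribution associated with $c(f)$. Sums over the internal index are implicit. A \emph{word} is a product of factors $b_j^\#$, $c^\#(f)$, $\bD[W]$ and $\cN_c$. An operator is \emph{local} if it is a series $\sum_r\lambda_rZ_r$ of words of bounded length, with $\sum|\lambda_r|<\infty$, in which all $f,W$ are in $\cS$ and satisfy $\|f\|_X\le1$ and $\|W\|_1+\|W\|_\infty\le1$. Put
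\[
\mathbb V=\frac12\int\bD[g]^2\,d\nu .
\]
This operator acts only on $\cF_c$, commutes with $\cN_c$ and annihilates $\Omega$.

\begin{lemma}[Local structure]\label{lem:structure}
The operators $\bW_1$ and $\bW_2-\mathbb V$ are local. Replacing $\cN_c$ by $\cN_c+m$ in their series gives $\bW_{1,m}$ and $\bW_{2,m}-\mathbb V$. Moreover $\bW_1=\bW^\circ+\bW'+\bW''$, where the three parts are local and
\begin{itemize}
\item[(i)] $\bW^\circ=\sum_{\omega\neq0}\bW^\circ_\omega$ is a finite sum of polynomials in $b_j^\#$ and $\cN_c$, with $[\bH_0,\bW_\omega^\circ]=\omega\bW^\circ_\omega$;
\item[(ii)] every word of $\bW'$ begins with some $c^*(f)$ or ends with some $c(f)$;
\item[(iii)] every word of $\bW''$ has the form $\int W(y)\,c_y^*Yc_y\,dy$, with $Y=b_j^\#$ or $Y=c^\#(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a linear map $g\mapsto Y[g]$ whose values are normal ordered polynomials in $a^\#$ with Schwartz kernels. Call it \emph{localized} if the seminorms of these kernels grow at most polynomially in $k$ for $g=e^{ik\cdot x}$, and if for $g=w(\cdot-y)$ the kernels are Schwartz jointly in $y$ and their own variables.

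By Lemma~\ref{lem:diag}, the operators $\cosh\alpha-1$ and $\sinh\alpha$ that define $\bU$ have Schwartz kernels. So does $Q-P_c$. It follows that $g_u$, $\bU^*a^\#(v_g)\bU$ and $\bU^*\dG(QgQ)\bU-\bD[g]$ are localized. Similarly, $\bU^*\cN\bU-\cN_c$ is a polynomial with Schwartz kernels. In particular, $m$ enters only through $\cN_c+m$.

After these substitutions, every term of $\bW_{i,m}$ is the $\nu$-integral of a product with exactly two factors that depend on $g$. If both are $\bD[g]$, the term is $\mathbb V$. If both are localized, the integral produces Schwartz kernels, because $\widehat w$ decays rapidly. Otherwise one factor is $\bD[g]$ and the other is a localized $Y[g]$. We then expand $Y[w(\cdot-y)]=\sum_rW_r(y)Y_r$ in Hermite functions $W_r$, and \eqref{eq:nu} gives
\[
\int\bD[g]\,Y[g]\,d\nu=\sum_r\bD[W_r]\,Y_r .
\]
The same holds in the other order. Finally, we expand all Schwartz kernels in products of Hermite functions. The coefficients decay rapidly, so the resulting series are local.

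Now move every $c^*$ in $\bW_1$ to the left and every $c$ to the right. Commutators such as $[\bD[W],c^*(f)]=c^*(WP_cf)$ keep us in the class of local operators. Count $\bD[W]$ and $\cN_c$ as having degree two. Then all words of $\bW_1$ have degree one or three. Those that contain some $\bD[W]$ form $\bW''$. Among the others, those that contain some $c^\#$ form $\bW'$. The remaining ones have degree one or three in the $b_j^\#$. Their frequencies are $\pm e_j$, $\pm(e_j+e_k+e_l)$ or $\pm(e_j+e_k-e_l)$, and none vanishes by (A3).
\end{proof}

\subsection{The effective generator}\label{sec:generator}

An operator $E$ on $\cF_b$ has \emph{frequency} $\omega$ if $[\bH_b,E]=\omega E$. Let $\iota:\cF_b\to\cF_+$ be the embedding $\zeta\mapsto\zeta\otimes\Omega$. We decompose
\[
\bW_{1,m}\,\iota=\sum_\omega\bT_{m,\omega},\qquad \bH_b\bT_{m,\omega}=\bT_{m,\omega}(\bH_b-\omega).
\]
The sum is finite, and $\omega$ is the energy given up by the bound modes. For $T>0$ put
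\[
\Sigma_m^T=\sum_\omega\int_0^T\Big(1-\frac sT\Big)\bT_{m,\omega}^*\,e^{is(\bH_c-\omega)}\,\bT_{m,\omega}\,ds .
\]
This operator commutes with $\bH_b$, whose eigenspaces have finite dimension. On each of them it has a limit $\Sigma_m$ as $T\to\infty$. Indeed, the components of $\bT_{m,\omega}$ with $\cN_c\ge1$ give an integrand bounded by $C\langle s\rangle^{-3/2}$, by (A2) and Lemma~\ref{lem:structure}. The component with $\cN_c=0$ has $\omega\ne0$, and $\int_0^T(1-s/T)e^{-is\omega}ds\to-i/\omega$.

Thus only the components with $\cN_c\ge1$ contribute to $\Sigma_m+\Sigma_m^*$. They contribute through their spectral density at $\omega$, which vanishes unless $\omega>0$. Since the degree is one or three, the terms with $\cN_c\ge1$ and $\omega>0$ are of the form $L_\ell\otimes F_\ell$. They contain no factor $\cN_c+m$. Hence, for any bounded sequence $(A_m)$ of operators on $\cF_b$,
\begin{multline}\label{eq:jump}
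\lim_{T\to\infty}\sum_\omega\int_{-T}^T\Big(1-\frac{|s|}T\Big)\bT_{m,\omega}^*A_{m+\cN_c}e^{is(\bH_c-\omega)}\bT_{m,\omega}\,ds\\
=\sum_{\ell,\ell'}\Gamma_{\ell'\ell}L_{\ell'}^*A_{m+r_\ell}L_\ell ,
\end{multline}
in the sense of matrix elements. In particular $\Sigma_m+\Sigma_m^*=\bG$. We define
\begin{equation}\label{eq:K}
\bK_m=\big(\iota^*\bW_{2,m}\iota\big)^\natural-\frac1{2i}(\Sigma_m-\Sigma_m^*),
\end{equation}
where $\natural$ denotes the component of frequency zero.

\section{Convergence to the Lindblad dynamics}\label{sec:convergence}

\subsection{Bound on the number of excitations}

\begin{lemma}[States of bounded energy]\label{lem:moments}
Fix $\Lambda>0$ and let $\Pi=\bU^*\one(\cL_0\le\Lambda)\bU$. For $N$ large and all $k\geq 0$,
\[
\|(\cN+1)^k\Pi\|\le C_k,\qquad\|\bH_0\Pi\|\le C,\qquad\|\one(\bH_0>\Lambda+1)\Pi\|\le C\eps .
\]
\end{lemma}

\begin{proof}
Let $\Pi'=\one(\cL_0\le\Lambda)$. Since $\cL_0\ge c_0\cN$ conserves $\cN$ on $\{\cN>N\}$, the range of $\Pi'$ lies in $\{\cN\le N\}$ for large $N$. There $\|\sigma_0[g]\Phi\|\le C\|(\cN+1)^{1/2}\Phi\|$. Hence $\cL_0-\dG(h)$ is bounded by $C(\cN+1)$, and it changes $\cN$ by at most two. For $k\ge1$ and $F=(\cN+1)^{k-1/2}$, we use the identity
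\[
F\cL_0F=\tfrac12\{F^2,\cL_0\}-\tfrac12[F,[F,\cL_0]] .
\]
The double commutator is bounded by $C_k(\cN+1)^{2k-2}$. Together with $\cL_0+c_0\ge c_0(\cN+1)$ and the Cauchy--Schwarz inequality, this gives
\[
\|(\cN+1)^k\Phi\|\le C_k\|(\cN+1)^{k-1}\cL_0\Phi\|+C_k\|(\cN+1)^{k-1}\Phi\|
\]
on the range of $\Pi'$. As $\cL_0\Pi'=\Pi'\cL_0\Pi'$ and $\|\cL_0\Pi'\|\le\Lambda$, the first bound follows by induction on $k$.

By \eqref{eq:expansion} we then have $\|(\bH_0+E_0-\bU^*\cL_0\bU)\Pi\|\le C\eps$, which gives the second bound. For $Y=\one(\bH_0>\Lambda+1)\Pi$ it also gives
\[
(\Lambda+1)\|Y\|\le\|(\bH_0+E_0)Y\|\le\Lambda\|Y\|+C\eps.\qedhere
\]
\end{proof}

It is enough to prove Theorem~\ref{thm:main} for data in the range of $\Pi$. Indeed, $\cL_0\to\bH$ on the core of $\bH$ formed by the images under $\bU$ of the finite-particle vectors in $D(\bH_0)$. So $\cL_0\to\bH$ in the strong resolvent sense. For $\chi\in C_c(\R)$ this implies
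\[
\bU^*\chi(\cL_0)\bU\,\Xi_N(0)\to\chi(\bH_0+E_0)\Xi_0 ,
\]
and the limit is as close to $\Xi_0$ as we wish. Both terms in \eqref{eq:intro} depend continuously on the initial vector, uniformly in $N$ and $t$.

From now on we therefore assume that $\Xi_N(0)=\Pi\,\Xi_N(0)\to\Xi_0$, without requiring normalization. Then $\Xi_N(t)=\Pi\,\Xi_N(t)$, so Lemma~\ref{lem:moments} applies at all times. We fix $\tau_0$ and write $\langle Z\rangle_t=\langle\Xi_N(t),Z\,\Xi_N(t)\rangle$.

\subsection{Bound on the incoming particles}

The commutator of an annihilation operator $a(f)$ with $\cL_0$ contains terms of order $\eps$ that stay large when $f$ is far from the well. They appear because removing any atom changes the size of the system. They cancel if we compare $\cL_0$ with $\cL_1$.

\begin{lemma}[Removing one atom]\label{lem:pull}
Let $\cL'=\cL_1+\eps^2w(0)/2$ and $\beta(f)=\bU a(f)\bU^*$. For $f\in\gH_+\cap H^2$,
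\[
\beta(f)\cL_0-\cL'\beta(f)=\beta(\xi f)+O(\eps\|f\|_{X^*}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:diag}, $\beta(\xi f)=[\beta(f),\bH]$. By Lemma~\ref{lem:diag}, $\beta(f)-a(f)=O(\|f\|_{X^*})$. Also $\cL_0-\bH$ and $\cL'-\bH$ are $O(\eps)$. So it suffices to prove that
\begin{equation}\label{eq:pull}
a(f)\cL_0-\cL'a(f)=[a(f),\bH]+O(\eps\|f\|_{X^*}).
\end{equation}
Since $a(f)\cN=(\cN+1)a(f)$, we have the exact identity
\[
a(f)\sigma_0[g]-\sigma_1[g]a(f)=\langle f,v_g\rangle\sqrt{(1-\eps^2\cN)_+}+\eps\,a(Qgf)=:\delta_g(f).
\]
Note that $|\langle f,v_g\rangle|\le C\|f\|_{X^*}$. Applying the identity once more, with $Qgf$ in place of $f$, we find
\begin{align*}
a(f)\sigma_0^2-\sigma_1^2a(f)&=\delta_g(f)\sigma_0+\sigma_1\delta_g(f)\\
&=2\langle f,v_g\rangle\varphi(v_g)+2\eps\,\sigma_1a(Qgf)+\eps\,\delta_g(Qgf)+O(\eps\|f\|_{X^*}).
\end{align*}
The first term is $[a(f),\varphi(v_g)^2]$. The third is $\eps^2a(Qg^2f)+O(\eps\|f\|_{X^*})$. Since $\int g^2d\nu=w(0)$, it is compensated by the constant in $\cL'$.

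It remains to show that $R(f)=\int\sigma_1[g]a(Qgf)\,d\nu$ is $O(\|f\|_{X^*})$. This expression is additive in $f\in L^2$, and clearly $R(f)=O(\|f\|_2)$. On the other hand, \eqref{eq:nu} gives
\[
\langle\Phi',R(f)\Phi\rangle=\int\overline{f(y)}\,\big\langle\sigma_1[w(\cdot-y)]\Phi',a_y\Phi\big\rangle\,dy .
\]
Extend $\sigma_1[g]$ linearly to complex $g$. By Plancherel's theorem,
\[
\int\|\sigma_1[w(\cdot-y)]\Phi'\|^2dy=\int|\widehat w(k)|^2\|\sigma_1[e^{ik\cdot x}]\Phi'\|^2\frac{dk}{(2\pi)^3}\le C\|(\cN+1)\Phi'\|^2 .
\]
Hence $|\langle\Phi',R(f)\Phi\rangle|\le C\|f\|_\infty\|(\cN+1)\Phi'\|\|\cN^{1/2}\Phi\|$. As $R(f)$ changes $\cN$ by at most two, $R(f)=O(\|f\|_\infty)$. Splitting $f$ into an $L^2$ part and an $L^\infty$ part proves \eqref{eq:pull}.
\end{proof}

Put $f_s=e^{is\xi}P_cf$. For large $s>0$ this is an incoming wave, which will reach the condensate after a time $s$. Define
\[
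\eta_N(f)^2=\int_0^{\tau_0N}\|c(f)\Xi_N(t)\|^2dt .
\]
The bound on $\cN$ alone would only give $\eta_N(f)\le C\eps^{-1}\|f\|_2$.

\begin{lemma}[Incoming particles]\label{lem:incoming}
For $f,W\in\cS$ we have
\begin{gather}
\sup_{s\ge0}\eta_N(f_s)\le C\|f\|_X,\qquad\lim_{s\to+\infty}\limsup_{N\to\infty}\eta_N(f_s)=0,\label{eq:incoming}\\
\int_0^{\tau_0N}\big\langle\bD[|W|]\big\rangle_t\,dt\le C\eps^{-6/7}\big(\|W\|_1+\|W\|_\infty\big).\label{eq:density}
\end{gather}
Moreover, $\eps\,\eta_N(f)\to0$ for every $f\in L^2$.
\end{lemma}

\begin{proof}
Let $s,t\ge0$. By Lemmas~\ref{lem:pull} and~\ref{lem:moments}, the derivative of
\[
[0,t]\ni t'\mapsto e^{it'\cL'}\beta(f_{s+t-t'})\,\bU\,\Xi_N(t')
\]
has norm at most $C\eps\|f_{s+t-t'}\|_{X^*}$. Integrating and using (A2), we get
\begin{equation}\label{eq:duhamel}
\|c(f_s)\Xi_N(t)\|\le\|c(f_{s+t})\Xi_N(0)\|+C\eps\langle s\rangle^{-1/2}\|f\|_X .
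\end{equation}
By (A2), $|\langle f_t,f_{t'}\rangle|\le C\langle t-t'\rangle^{-3/2}\|f\|_X^2$. Schur's test then gives the operator bound $\int_\R|f_t\rangle\langle f_t|\,dt\le C\|f\|_X^2$. Therefore
\[
\int_\R\|c(f_t)\Xi\|^2dt\le C\|f\|_X^2\|\cN^{1/2}\Xi\|^2\qquad\text{for all }\Xi .
\]
The moment bounds imply $\|\cN^{1/2}(\Xi_N(0)-\Xi_0)\|\to0$. Taking the $L^2$ norm of \eqref{eq:duhamel} over $t\in[0,\tau_0N]$, we obtain the first part of \eqref{eq:incoming} and
\[
\limsup_{N\to\infty}\eta_N(f_s)\le\Big(\int_s^\infty\|c(f_t)\Xi_0\|^2dt\Big)^{1/2}+C\langle s\rangle^{-1/2}\|f\|_X .
\]
This gives the second part. The last assertion follows from \eqref{eq:incoming} by density.

For \eqref{eq:density}, let $0<\delta\le1$ and $J=e^{\delta^2\Delta}$. We have
\[
|W|\le2J|W|J+2\|W\|_\infty(1-J)^2 .
\]
The first term is $2\int|W(y)|\,|J_y\rangle\langle J_y|\,dy$, where $J_y$ is a Gaussian with $\|J_y\|_X\le C\delta^{-3/2}$. For the second, $P_c(1-J)^2P_c\le\delta^4P_c\Delta^2P_c\le C\delta^4\xi^2$ and $\dG(\xi^2)\le\bH_0^2$. By \eqref{eq:incoming} and Lemma~\ref{lem:moments}, the left side of \eqref{eq:density} is at most
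\[
C\delta^{-3}\|W\|_1+C\eps^{-2}\delta^4\|W\|_\infty .
\]
We choose $\delta=\eps^{2/7}$.
\end{proof}

\subsection{Time averages}

Fix an observable $A=E\otimes\chi_{m_0}$, where $E=|n\rangle\langle n'|$ for two vectors of the occupation basis of $\cF_b$. Let $\omega_0$ be the frequency of $E$. Put $A_m=\delta_{m,m_0}E$, so that $A=A_{\cN_c}$. For $0\le\tau\le\tau_0$ we define
\[
\M(Z)=\eps^2\int_0^{\tau N}e^{-i\omega_0t}\langle Z\rangle_t\,dt .
\]
All error terms below are uniform in $\tau\in[0,\tau_0]$.

Let $Z$ be bounded and supported on sectors with a bounded number of particles, and set $Z(s)=e^{-i\omega_0s}e^{is\bH_0}Ze^{-is\bH_0}$. We differentiate $e^{-i\omega_0t}\langle Z(s)\rangle_t$ in $t$, using \eqref{eq:expansion}, and integrate over $[0,\tau N]$. By Lemma~\ref{lem:moments}, this gives
\begin{equation}\label{eq:average}
\partial_s\M(Z(s))=-\eps\,\M\big(i[\bW_1,Z(s)]\big)+O(\eps^2),
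\end{equation}
uniformly in $s$. In particular,
\begin{equation}\label{eq:oscillate}
\M(Z)=O(\eps)\qquad\text{if }[\bH_0,Z]=\omega Z\text{ with }\omega\ne\omega_0 .
\end{equation}

The next lemma says that, on average, the continuum is empty near the well. The escaped atoms are felt only through their number.

\begin{lemma}[Local vacuum]\label{lem:vacuum}
Let $Z=Z_1AZ_2$, where $Z_1,Z_2$ are words with $f\in L^2$ and $W\in\cS$. Let $Z^{(m)}$ be obtained by replacing $\cN_c$ by $\cN_c+m$ everywhere, including in $A$. Let $\widehat Z_m$ be the component of frequency $\omega_0$ of $\iota^*Z^{(m)}\iota$, and put $\widehat Z=\sum_m\widehat Z_m\otimes\chi_m$. Then
\[
\M(Z)=\M(\widehat Z)+o(1)\qquad\text{as }N\to\infty .
\]
\end{lemma}

\begin{proof}
Move every $c^*$ to the left and every $c$ to the right. We use the canonical commutation relations, the commutators with $\bD[W]$, and the rule $c(f)F(\cN_c)=F(\cN_c+1)c(f)$ with its adjoint. Functions of $\cN_c$ commute with $\bD[W]$. The result is
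\[
Z=\sum_iE_i\otimes F_i(\cN_c)+Z',
\]
with finitely many finite-rank operators $E_i$ and finitely supported functions $F_i$. Each term of $Z'$ begins with $c^*(f)$, or ends with $c(f)$, or ends with $\bD[W]$. The same computation is valid with $\cN_c+m$ in place of $\cN_c$. It gives $\iota^*Z^{(m)}\iota=\sum_iF_i(m)E_i$.

By Lemma~\ref{lem:moments}, a term of $Z'$ of the first two kinds contributes at most $C\eps\,\eta_N(f)$ to $\M(Z)$. For the third kind we use
\[
|\langle\Xi',\bD[W]\Xi\rangle|\le\|W\|_\infty^{1/2}\|\cN^{1/2}\Xi'\|\,\langle\Xi,\bD[|W|]\Xi\rangle^{1/2}.
\]
So $\M(Z')\to0$ by Lemma~\ref{lem:incoming}. The components of $E_i$ with frequency different from $\omega_0$ are negligible by \eqref{eq:oscillate}.
\end{proof}

For words of a given length, $|\M(Z)|$ and $\|\widehat Z\|$ are bounded in terms of the norms $\|f\|_2$ and $\|W\|_\infty$. By dominated convergence, the lemma therefore extends to the series and to the integrals over bounded intervals that occur below.

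\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varrho^N_m(\tau)=e^{it\bH_b}\rho_{N,m}(t)e^{-it\bH_b}$ with $t=\tau N$. For a sequence $A'=(A'_m)$ we write $\Tr(A'\varrho)=\sum_m\Tr(A'_m\varrho_m)$. Then $\Tr(A\varrho^N(\tau))=e^{-i\omega_0t}\langle A\rangle_t$. The remainder in \eqref{eq:expansion} contributes $O(\eps)$ over a time $\tau N$, so
\begin{equation}\label{eq:start}
\Tr\big(A\varrho^N(\tau)\big)-\Tr\big(A\varrho^N(0)\big)=\eps^{-1}\M\big(i[\bW_1,A]\big)+\M\big(i[\bW_2,A]\big)+O(\eps).
\end{equation}

\medskip\noindent{\bf The quartic term.}
Since $\mathbb V$ commutes with $A$, Lemmas~\ref{lem:structure} and~\ref{lem:vacuum} give
\begin{equation}\label{eq:quartic}
\M\big(i[\bW_2,A]\big)=\M\Big(\sum_mi\big[(\iota^*\bW_{2,m}\iota)^\natural,A_m\big]\otimes\chi_m\Big)+o(1).
\end{equation}

\medskip\noindent{\bf The cubic term.}
We have $c_yA=(E\otimes\chi_{m_0-1})c_y$. So the commutator of $A$ with a word of $\bW''$ equals $\int W(y)c_y^*Y'c_y\,dy$, with $\|Y'\|\le C$. Its expectation is at most $C\langle\bD[|W|]\rangle_t$ in absolute value. By \eqref{eq:density},
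\begin{equation}\label{eq:Wpp}
\eps^{-1}\M\big(i[\bW'',A]\big)=O(\eps^{1/7}).
\end{equation}
Now let $\widetilde\bW=\bW^\circ+\bW'$ and $B=i[\widetilde\bW,A]$. We integrate \eqref{eq:average} with $Z=B$ from $0$ to $s$, and then average over $s\in[0,T]$. This yields
\begin{multline}\label{eq:Fejer}
\eps^{-1}\M(B)=\frac1T\int_0^T\eps^{-1}\M(B(s))\,ds\\
+\int_0^T\Big(1-\frac sT\Big)\M\big(i[\bW_1,B(s)]\big)\,ds+O(\eps T).
\end{multline}

We claim that the first term on the right side vanishes when $N\to\infty$ and then $T\to\infty$. The part $i[\bW^\circ_\omega,A]$ of $B$ has frequency $\omega_0+\omega$, with $\omega\neq0$. Its contribution to $\eps^{-1}\M(B(s))$ is $e^{i\omega s}$ times a number that is bounded by \eqref{eq:oscillate}. Its average over $s$ is thus at most $C/T$.

For $i[\bW',A]$ we use Lemma~\ref{lem:structure}(ii) and move $A$ past the extreme factor $c^\#(f)$. This writes $i[\bW',A]$ as a series, with summable coefficients $\lambda_r$, of terms $Z_rc(f^r)$ and $c^*(f^r)Z_r$ with $\|Z_r\|\le C$. Conjugation by $e^{is\bH_0}$ replaces $f^r$ by $f^r_s$. So the contribution to $\eps^{-1}\M(B(s))$ is at most
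\[
C\sum_r|\lambda_r|\,\eta_N(f^r_s).
\]
The claim now follows from \eqref{eq:incoming} and dominated convergence.

\medskip\noindent{\bf The golden rule.}
We have $B(s)=i[\widetilde\bW(s),A]$, where $\widetilde\bW(s)=e^{is\bH_0}\widetilde\bW e^{-is\bH_0}$. We apply Lemma~\ref{lem:vacuum} to
\begin{align*}
Z&=i[\bW_1,B(s)]\\
&=\bW_1A\widetilde\bW(s)+\widetilde\bW(s)A\bW_1-\bW_1\widetilde\bW(s)A-A\widetilde\bW(s)\bW_1 .
\end{align*}
Since $\bW''\iota=0$ and $\iota^*\bW''=0$,
\[
\widetilde\bW^{(m)}(s)\,\iota=\sum_\omega e^{is(\bH_c-\omega)}\bT_{m,\omega},\qquad
\iota^*\widetilde\bW^{(m)}(s)=\sum_\omega\bT_{m,\omega}^*e^{-is(\bH_c-\omega)} .
\]
Hence $\iota^*Z^{(m)}\iota$ is a double sum over $\omega$ and $\omega'$. Its component of frequency $\omega_0$ consists of the terms with $\omega'=\omega$. It follows that
\begin{align*}
\int_0^T\Big(1-\frac sT\Big)\widehat Z_m\,ds&=\sum_\omega\int_{-T}^T\Big(1-\frac{|s|}T\Big)\bT_{m,\omega}^*A_{m+\cN_c}e^{is(\bH_c-\omega)}\bT_{m,\omega}\,ds\\
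&\quad-\Sigma_m^TA_m-A_m(\Sigma_m^T)^* .
\end{align*}
These operators vanish for $m>m_0$ and act in a fixed finite-dimensional space. By Section~\ref{sec:generator}, they converge in norm, as $T\to\infty$, to
\[
\sum_{\ell,\ell'}\Gamma_{\ell'\ell}L_{\ell'}^*A_{m+r_\ell}L_\ell-\frac12\{\bG,A_m\}-i\Big[\frac{\Sigma_m-\Sigma_m^*}{2i},A_m\Big].
\]
Adding the operator in \eqref{eq:quartic} gives exactly $(\gL^*A)_m$, where $\gL^*$ is the dual of $\gL$.

\medskip\noindent{\bf Conclusion.}
We insert \eqref{eq:quartic}, \eqref{eq:Wpp} and \eqref{eq:Fejer} into \eqref{eq:start}, and let $N\to\infty$ and then $T\to\infty$. Since $\gL^*A$ has frequency $\omega_0$, we obtain
\begin{equation}\label{eq:weak}
\Tr\big(A\varrho^N(\tau)\big)=\Tr\big(A\varrho^N(0)\big)+\int_0^\tau\Tr\big((\gL^*A)\varrho^N(\tau')\big)\,d\tau'+o(1),
\end{equation}
uniformly for $\tau\le\tau_0$.

Let $\widetilde\varrho^N$ be the compression of $\varrho^N$ to $\mathcal R_{\Lambda+1}$. Because $\bH_b+c_0\cN_c\le\bH_0$, Lemma~\ref{lem:moments} gives $\sum_m\Tr|\varrho^N_m-\widetilde\varrho^N_m|\le C\eps$. Finitely many observables $A$ span the dual of $\mathcal R_{\Lambda+1}$, and this space is invariant under $\gL$. So \eqref{eq:weak} becomes
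\[
\widetilde\varrho^N(\tau)=\varrho(0)+\int_0^\tau\gL\widetilde\varrho^N(\tau')\,d\tau'+o(1)
\]
in a finite-dimensional space. Gronwall's inequality gives $\widetilde\varrho^N(\tau)\to e^{\tau\gL}\varrho(0)$ uniformly on $[0,\tau_0]$, and \eqref{eq:intro} follows.
\end{proof}

\appendix

\section{Diagonalization of the Bogoliubov Hamiltonian}\label{app:diag}

The algebra below is that of Grech and Seiringer \cite{GS}. What we need in addition is the spatial decay of the kernels.

\begin{lemma}\label{lem:diag}
Under {\rm(A1)} there is a real symmetric operator $\alpha\le0$ on $\gH_+$, with Schwartz kernel, such that \eqref{eq:diag} holds with
\[
\bU=\exp\Big(\frac12\iint\alpha(x,y)(a_x^*a_y^*-a_xa_y)\,dx\,dy\Big),\qquad\xi=e^{-\alpha}he^{-\alpha}\ge c_0 .
\]
We have $\bU^*a(f)\bU=a(\cosh\alpha\,f)+a^*(\sinh\alpha\,\bar f)$. The operators $\cosh\alpha-1$, $\sinh\alpha$ and $\xi-h$ have Schwartz kernels.
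\end{lemma}

\begin{proof}
Let $D=h|_{\gH_+}$ and $K=\int|v_g\rangle\langle v_g|\,d\nu\ge0$. The kernel of $K$ is the projection onto $\gH_+\otimes\gH_+$ of $w(x-y)u(x)u(y)^T$, so it is Schwartz. Put
\[
Y=\big(D^{1/2}(D+2K)D^{1/2}\big)^{1/2},\qquad Z=D^{1/2}Y^{-1}D^{1/2}.
\]
Then $D\le Y\le CD$, so $C^{-1}\le Z\le1$, and $Z(D+2K)Z=D$. From the formula $Y^{-1}=\frac2\pi\int_0^\infty(Y^2+t^2)^{-1}dt$ and the resolvent identity,
\[
Z-1=-\frac4\pi\int_0^\infty\frac D{D^2+t^2}\,K\,D^{1/2}(Y^2+t^2)^{-1}D^{1/2}\,dt .
\]
The factor to the right of $K$ has norm at most $C\langle t\rangle^{-1}$. The factor to its left is the mean of $(D+it)^{-1}$ and $(D-it)^{-1}$. These are restrictions of resolvents of $h+c_0|u\rangle\langle u|\ge c_0$. Commuting such a resolvent repeatedly with $x$ and $\nabla$ shows that it maps $\cS$ to $\cS$, with bounds $C\langle t\rangle^{-1}$. Hence $Z-1$ maps $L^2$ continuously into $\cS$.

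A symmetric operator $S$ with this property has a Schwartz kernel, because $(1+x^2-\Delta)^kS$ is Hilbert--Schmidt for every $k$ and the kernel is symmetric. The same applies to $F(Z)$ for any real analytic $F$ on $(0,\infty)$ with $F(1)=0$, since $F(Z)$ is $Z-1$ times a bounded operator. We take $\alpha=\frac12\log Z$. This proves the claims on the kernels.

The action of $\bU$ on $a(f)$ is the standard one. The commutators of $\log\bU$ with $\cN$ and $\dG(h)$ are quadratic with Schwartz kernels, so $\bU$ preserves the domains of $\cN^k$ and of $\dG(h)$. In terms of $\mathsf x=(a+a^*)/\sqrt2$ and its conjugate field $\mathsf p$, the operator $\bH$ is $\frac12\mathsf pD\mathsf p+\frac12\mathsf x(D+2K)\mathsf x$, normal ordered, plus a constant. Conjugation by $\bU$ replaces $\mathsf x$ by $e^\alpha\mathsf x$ and $\mathsf p$ by $e^{-\alpha}\mathsf p$. Since $e^\alpha(D+2K)e^\alpha=e^{-\alpha}De^{-\alpha}=\xi$, we obtain \eqref{eq:diag}. Finally $E_0\ge0$ because $\bH\ge0$.
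\end{proof}

\section{Proof of Proposition~\ref{prop:weak}}\label{app:weak}

\noindent{\bf Step 1: The assumptions.}
We may suppose that the ground state $u_0$ of $-\Delta+V$ lies in the first component. The implicit function theorem gives a real normalized solution of \eqref{eq:Hartree} in that component, with $u=u_0+O(\kappa)$ in $H^2$ and $\mu=E_*+O(\kappa)$. Since $\mu$ stays below the essential spectrum, the equation shows that $u$ is bounded in $\cS$ uniformly in $\kappa$. The spectral gap persists, so (A1) holds with $c_0$ independent of $\kappa$.

The bounds in Lemma~\ref{lem:diag} are then uniform in $\kappa$. They give $\alpha=O(\kappa)$ in $\cS$, with $\alpha$ acting only in the first component. Extend $\xi$ by $\xi u=0$. Up to an additive constant, its $p$-th block is
\[
H=H^0+R,\qquad H^0=-\Delta+V_p,\qquad\|R\|_{X^*\to X}\le C\kappa .
\]
Let $P^0$ be the projection onto the finitely many bound states of $H^0$. We use the following theorem \cite{JSS,GoS}: if $V_p\in C_c^\infty(\R^3)$ is real and zero is neither an eigenvalue nor a resonance, then $\|e^{isH^0}(1-P^0)\|_{L^1\to L^\infty}\le C|s|^{-3/2}$. Together with unitarity, this gives the bound $C\langle s\rangle^{-3/2}$ from $X$ to $X^*$.

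Let $P$ be the Riesz projection of $H$ for a contour around the eigenvalues of $H^0$. On this contour the resolvent of $H^0$ is bounded on $X$ and on $X^*$. A Neumann series gives $\|P-P^0\|_{X^*\to X}\le C\kappa$. The corresponding eigenfunctions of $H$ can be chosen real, and they are Schwartz because their eigenvalues are negative.

We now argue perturbatively in $L^2+L^\infty$, as in \cite{RSS}. For $\phi(s)=e^{isH}(1-P)f$ we have $P^0\phi=(P^0-P)\phi$ and
\begin{align*}
(1-P^0)\phi(s)&=e^{isH^0}(1-P^0)(1-P)f\\
&\quad+i\int_0^se^{i(s-s')H^0}(1-P^0)R\phi(s')\,ds'.
\end{align*}
Thus the finite quantity $y_S=\sup_{|s|\le S}\langle s\rangle^{3/2}\|\phi(s)\|_{X^*}$ satisfies $y_S\le C\|f\|_X+C\kappa y_S$. For small $\kappa$ this proves (A2). Assumption (A3) holds because $e_j\to e_j^0$.

\medskip\noindent{\bf Step 2: The rates to leading order.}
In both examples the $e_j^0$ are simple, so $\psi_j\to\psi_j^0$ in $X$. Since $\alpha=O(\kappa)$, the leading term of $F_\ell$ can be computed with $\bU=1$. We find $F_\ell=\kappa P_c(F^0+o(1))$, with the error measured in $X$, where
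\begin{align*}
F^0&=\psi_1^0\;w*(u_0\cdot\psi_1^0)&&\text{for }L_\ell=b_1^2,\\
F^0&=u_0\;w*(\psi_1^0\cdot\psi_2^0)+\psi_2^0\;w*(u_0\cdot\psi_1^0)&&\text{for }L_\ell=b_1^*b_2 .
\end{align*}
The constant in (A2) is uniform in $\kappa$. By dominated convergence, $\kappa^{-2}\Gamma_{\ell\ell}$ tends to $2\pi$ times the spectral density of $-\Delta+V$ in $F^0$ at the energy $E_*+\omega_\ell^0$, where $\omega_\ell^0=\lim_{\kappa\to0}\omega_\ell$.

In the examples $F^0$ lies in the first component, $z_1=0$ and $E_*+\omega^0_\ell>0$. By the eigenfunction expansion \cite[Section XI.6]{RS}, this density is a positive multiple of $\int_{S^2}|\langle\phi_\theta,F^0\rangle|^2d\theta$. Here $\phi_\theta$ are the distorted plane waves of $-\Delta+V_1$ at that energy. They are bounded and depend continuously on $\theta$. It is therefore enough to find one $\theta$ with $\langle\phi_\theta,F^0\rangle\ne0$.

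\medskip\noindent{\bf Step 3: Example (a).}
Let $V=\lambda\big(V_0(\cdot-a)+V_0(\cdot+a)\big)$, where $0\not\equiv V_0\le0$ is radial and in $C_c^\infty$. For large $|a|$, the zero-energy Birman--Schwinger operator is close to the direct sum of two copies of the one for a single well. Its two largest eigenvalues are therefore separated from the rest. The largest is simple with an even eigenfunction, and the second has an odd eigenfunction.

Take $\lambda$ slightly above the threshold for the second bound state. Then zero is neither an eigenvalue nor a resonance. There are exactly two bound states, an even $u_0$ and an odd $\psi$. The energy of $\psi$ is close to zero, so $E_*+2e_1^0>0$.

The function $\phi=\phi_\theta+\phi_{-\theta}$ is even and not identically zero, and
\[
\langle\phi,F^0\rangle=(2\pi)^{-3}\int\widehat w(k)\,\overline{\widehat{\phi\psi}(k)}\;\widehat{u_0\psi}(k)\,dk .
\]
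The functions $\phi\psi$ and $u_0\psi$ are odd and decay exponentially. By unique continuation they are not identically zero. The product of their Fourier transforms in the integral is thus even, real analytic and not identically zero. So the integral is nonzero for some even $\widehat w\ge0$ in $C_c^\infty$.

\medskip\noindent{\bf Step 4: Example (b).}
Let $w\not\equiv0$ and $z_1=0$. Let $-\Delta+V_1$ have exactly one bound state and no eigenvalue or resonance at zero. For $V_2$ take the well of Step 3, rescaled so that the gap between its two levels exceeds $|E_*|$, and translated by a vector $d$. Take $z_2$ so large that $0<e_1^0<e_2^0<2e_1^0$. Then the hypotheses of the proposition hold.

Both modes lie in the second component, so $u_0\cdot\psi_1^0=0$. Let $\pi$ be the product of the two modes for $d=0$. Then
\[
\langle\phi_\theta,F^0\rangle=\int\overline{\phi_\theta(x)}\,u_0(x)\,(w*\pi)(x-d)\,dx .
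\]
As a function of $d$, this has Fourier transform $\overline{\widehat{\phi_\theta u_0}}\,\widehat w\,\widehat\pi$, up to a reflection. The first and the last factors are real analytic and not identically zero. Hence $\langle\phi_\theta,F^0\rangle\ne0$ for $d$ in a non-empty open set.

Finally, $e_2$ is a simple eigenvalue of $\bH_b$, and no other channel releases the energy $e_2-e_1$. So $\gamma\ge\Gamma_{\ell\ell}>0$ for $\zeta=b_2^*\Omega$ in Corollary~\ref{cor:life}. \qed

\end{document}
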